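\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

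\begin{document}

\title[Ergodicity of expanding Abelian extensions]{Ergodicity of translation flows on expanding Abelian covers and extensions in pseudo-Anosov directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stable flow of a linear pseudo-Anosov map and its lifts to $\Z^d$-covers and $\R^d$-extensions defined by cohomology classes that the map expands. The map need not lift, and orbits diffuse at a polynomial rate. Suppose that the leading eigenvalues of the classes are real, Galois conjugate and of distinct moduli. If the sum $\alpha$ of their exponents is less than the entropy of the displacement, we prove that circle-valued first integrals are the only obstruction to ergodicity. The threshold cannot be raised, and in the ergodic case ergodic integrals have order $t^{1-\alpha}$. As applications, we classify the piecewise smooth real cocycles over self-similar interval exchanges with irreducible, pinching period matrix, and we obtain explicit ergodic $\Z$-covers with polynomial diffusion. The proof combines entropy, the subspace theorem and a logarithmic Sobolev inequality.
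\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
An Abelian cover of a compact translation surface is determined by finitely many cohomology classes, and the first question about its translation flow is whether Lebesgue measure is ergodic. Suppose that the flow runs along the stable foliation of a pseudo-Anosov map $T$. If $T$ fixes the classes, then it lifts to the cover and commutes with the deck group. In this case the flow is ergodic \cite{Tum,BFRT}, and Artigiani, Castorrini, Ravotti and Tumarkin \cite{ACRT} describe its Maharam measures and ergodic integrals through twisted transfer operators. They ask what happens for covers that are not self-similar.

A pseudo-Anosov map seldom fixes a cohomology class. A typical class is expanded, at some rate $\theta>1$, and then the displacement of an orbit of length $\lambda^n$ has size $\theta^n$, where $\lambda$ is the stretch factor. The usual ergodicity criteria look for rigid towers along which the displacement stays bounded, and renormalization no longer supplies them. Each twisted transfer operator is sent to a different one, so there is no spectral gap to use either.

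In this paper we treat expanding classes. The answer is governed by a competition between entropy and volume. An orbit of length $\lambda^n$ produces a certain amount of entropy in homology, and it has a box of a certain volume to fill. When the entropy wins, the flow is ergodic unless there is an explicit arithmetic obstruction.

\subsection{Some previous results}
Conze and Fr\k{a}czek \cite{CF} studied cocycles over interval exchanges of periodic type, which are the Poincar\'e maps of our flows. They proved ergodicity for piecewise linear cocycles of nonzero slope, for classes of step cocycles fixed by renormalization, and for certain cocycles from which the expanding part has been subtracted. For extensions of locally Hamiltonian flows, see \cite{FU2}. Hubert and Weiss \cite{HW} proved ergodicity of $\Z$-covers of lattice surfaces that contain an infinite strip. Chaika and Robertson \cite{CR}, and Argentieri, Berk and Trujillo \cite{ABT}, treated step functions with additional discontinuities at random positions. Such cocycles do not come from cohomology classes of the given surface.

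For classes with a positive exponent the main known results are negative. Fr\k{a}czek and Ulcigrai \cite{FU} showed that the wind-tree model, and the recurrent unramified $\Z$-covers of square-tiled surfaces of genus two, are non-ergodic in almost every direction. The reason is a circle-valued first integral built from the stable space in cohomology. We know of no earlier proof of ergodicity for an expanding class in a pseudo-Anosov direction.

Our methods come from the study of self-similar measures. The use of an entropy gap between scales goes back to Hochman \cite{Ho}. The multiplication of smoothing estimates is due to Varj\'u \cite{Va}, Kittle \cite{Ki}, and Kittle and Kogler \cite{KK}. Setting aside a few digits to obtain Fourier decay is an idea of Shmerkin \cite{Sh}. Cheng, Fang, Ma and Zhang \cite{CFMZ1,CFMZ2} recently proved absolute continuity of algebraic Bernoulli convolutions above the entropy threshold. They report related results of Kittle and Kogler, Cohen, and Hokanson \cite[\S1.4]{CFMZ2}. Our Theorem~\ref{thm:defect} is a self-affine statement of the same kind, and Lemma~\ref{lem:carries} adapts their use of the subspace theorem. We prove both in full. The logarithmic Sobolev argument in Section~\ref{sec:LSI} replaces their counting of error sequences. It is modelled on sharp threshold arguments in probability and coding theory \cite{Ro,KKMPSU}.

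\subsection{Setting}\label{sec:setting}
Let $S$ be a compact translation surface, let $\Sigma$ be a nonempty finite set containing its singularities, and put $S_0=S\setminus\Sigma$. Let $T$ be a linear pseudo-Anosov map preserving $\Sigma$, with derivative $\diag(\lambda^{-1},\lambda)$, $\lambda>1$. We study the horizontal flow $\phi_t$. Write $A$ for the action of $T^{-1}$ on $\Lambda_0=H_1(S_0,\Z)$ and $B$ for the transposed action on $H^1(S_0,\R)$. Let $E^s=\{x:B^nx\to0\}$.

Let $\omega=(\omega_1,\dots,\omega_d)$ be linearly independent classes in $H^1(S_0,\R)$, viewed as a homomorphism $\Lambda_0\to\R^d$, and let $\Gamma$ be the closure of its image. The flat $\Gamma$-bundle $S_\omega$ with holonomy $\omega$ carries a lift of $\phi_t$. This lift preserves the measure $\mu$ that is locally the product of area and Haar measure. If $\Gamma=\Z^d$, then $S_\omega$ is a $\Z^d$-cover. If $\Gamma=\R^d$, the flow is a real skew product. We say that $\omega$ has \emph{zero drift} if it vanishes on the asymptotic cycle of $\phi_t$. Put
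\[
\Gamma^\perp=\{t\in\R^d: t\cdot\omega\in H^1(S_0,\Z)\},\qquad
\cE(\omega)=\{t\in\R^d:t\cdot\omega\in H^1(S_0,\Z)+E^s\}.
\]
Every $t\in\cE(\omega)\setminus\Gamma^\perp$ gives a nonconstant first integral with values in the circle.

\begin{definition}
Let $W\subset H^1(S,\Q)$ be an invariant subspace on which $B$ has irreducible characteristic polynomial. We call $\omega$ \emph{simply expanding, with leading space $W$}, if the following holds after a linear change of coordinates in $\R^d$. There are eigenvectors $\pi_i\in W\otimes\R$ with $B\pi_i=\theta_i\pi_i$ and $|\theta_1|>\dots>|\theta_d|>1$, such that
\[
\limsup_{n\to\infty}|B^n(\omega_i-\pi_i)|^{1/n}<|\theta_i|\qquad(1\le i\le d).
\]
We set $\alpha(\omega)=\sum_i\log|\theta_i|/\log\lambda$.
\end{definition}

The lower order terms $\omega_i-\pi_i$ are arbitrary. In particular, the span of the $\omega_i$ need not be invariant, so $T$ need not lift to $S_\omega$.

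Let $I$ be a vertical transversal as in Section~\ref{sec:towers}. For $x\in I$, follow the orbit of $x$ backwards until it meets $T^{-n}I$. Let $Z_n(x)\in\Lambda_0$ be the class of this orbit segment, oriented towards $x$ and closed up inside $I$. The \emph{entropy of the displacement} in $W$ is
\[
\fh(W)=\liminf_{n\to\infty}\frac{H(Z_n \bmod W^\perp)}{n\log\lambda}\in[0,1],
\]
where $H$ is Shannon entropy, $x$ is uniformly distributed in $I$, and $W^\perp\subset\Lambda_0$ is the annihilator of $W$. If $\lambda$ or $\lambda^{-1}$ is an eigenvalue on $W$, then $\fh(W)=1$ (Lemma~\ref{lem:full}).

\subsection{Main results I: ergodicity}

\begin{bigthm}[Ergodicity below the entropy threshold]\label{A}
Let $\omega$ be simply expanding with leading space $W$, and suppose that $\alpha(\omega)<\fh(W)$. Then the flow on $(S_\omega,\mu)$ is ergodic if and only if $\cE(\omega)=\Gamma^\perp$.
\end{bigthm}

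\begin{bigthm}[The threshold cannot be raised]\label{B}
Suppose that $\omega$ is simply expanding with leading space $W$ and that $\omega_i=\pi_i$ for all $i$. If $\alpha(\omega)>\fh(W)$, then the flow on $S_\omega$ is not ergodic.
\end{bigthm}

We call $T$ \emph{irreducible and pinching} if its characteristic polynomial on $H^1(S,\R)$ is irreducible over $\Q$ and its roots have distinct moduli. For the genericity of conditions of this type, see \cite{Ha,Ri}. For such maps Theorem~\ref{A} applies to every expanding real class of zero drift.

\begin{bigthm}[Real extensions]\label{C}
Let $T$ be irreducible and pinching. Suppose that $\omega$ has zero drift and that $B^n(t\cdot\omega)$ is unbounded for every $t\ne0$. Then $\omega$ is simply expanding and $\Gamma=\R^d$. The flow on $S_\omega$ is ergodic if $\alpha(\omega)<1$, and this inequality always holds when $d=1$.
\end{bigthm}

This settles the expanding case that the results of \cite{CF} leave open, for the corresponding interval exchanges.

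\begin{bigcor}[Cocycles over self-similar interval exchanges]\label{D}
Consider an interval exchange of periodic type whose period matrix has characteristic polynomial $P(x)(x-1)^{k}$, where $P$ is irreducible and has roots of distinct moduli. Let $\varphi$ be a real function of zero mean that is $C^2$ on the closure of each exchanged interval. Then either the skew product by $\varphi$ is ergodic on $I\times\R$, or $\varphi$ is cohomologous to a step function fixed by renormalization. If $k=0$, then $\varphi$ is either ergodic or a coboundary.
\end{bigcor}

For covers there is also a class of maps for which the hypotheses hold automatically. The Sah--Arnoux--Fathi invariant of $T$ vanishes exactly when $\lambda$ and $\lambda^{-1}$ are not Galois conjugate \cite{DS}.

\begin{bigcor}[Ergodic covers with polynomial diffusion]\label{E}
Suppose that $\lambda$ is totally real of odd prime degree, so that it is not conjugate to $\lambda^{-1}$. Let $W$ be the irreducible rational subspace on which $\lambda^{-1}$ is an eigenvalue. For every primitive integral class $\omega\in W$ we have $0<\alpha(\omega)<1$, and the flow on the $\Z$-cover $S_\omega$ is ergodic.
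\end{bigcor}

Appendix~\ref{sec:examples} gives an example of genus three with $\alpha\approx0.727$.

\subsection{Main results II: ergodic integrals}
For self-similar $\Z^d$-covers, ergodic integrals at Lebesgue-typical points grow like $t/(\log t)^{d/2}$ \cite{BFRT}. For expanding classes they lose a power of $t$.

\begin{bigthm}[Order of ergodic integrals]\label{F}
In the ergodic case of Theorem~\ref{A}, there are functions $\Phi_t\ge0$ on $S_\omega$ such that, for every $f\in L^1(\mu)$ and almost every $z$,
\[
\int_0^tf(\phi_sz)\,ds=t^{1-\alpha(\omega)}\,\Phi_t(z)\,\bigl(\mu(f)+o(1)\bigr).
\]
Moreover, $\lim_{K\to\infty}\limsup_{t\to\infty}\PP(\Phi_t\notin[K^{-1},K])=0$ for every probability $\PP\ll\mu$.
\end{bigthm}

\subsection{A road map to the proof of Theorem~\ref{A}}
Ergodicity means that the law of $\omega(Z_n)$ becomes invariant under bounded translations, although it is spread over an exponentially large box.

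\underline{Step 1: independent digits.} A coupling replaces $Z_n$ by a sum $\sum A^k\xi_k$ of independent digits, with a small loss of entropy.

\underline{Step 2: the leading terms.} The sum $\pi(\sum A^k\xi_k)$ is self-affine. An essential value argument shows that its entropy defect at $n$ scales below the top tends to zero. Liouville's inequality improves this to $O(n^{-c})$.

\underline{Step 3: a sharp threshold.} We erase digits at random and differentiate the defect in the erasure probability. The subspace theorem controls the bulk of the defect, and a logarithmic Sobolev inequality controls its tail. The resulting differential inequality makes the defects summable.

\underline{Step 4: lower order terms.} At scale $k$, the class $\omega$ agrees with $\pi$ over a window of length $ck$. Summability therefore transfers to $\omega$, whose law is uniformly integrable on its box.

\underline{Step 5: unit scale.} Uniform integrability allows the use of Plancherel's theorem, and only the frequencies in $\cE(\omega)$ survive.

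\subsection{Future directions}
We do not treat non-real leading eigenvalues or the critical case $\alpha=\fh(W)$. We prove Theorem~\ref{B} only for invariant spans, although we expect it to hold in general. It would also be useful to estimate $\fh(W)$ for square-tiled surfaces, where Lemma~\ref{lem:full} does not apply to the classes of zero drift.

\subsection{Organization of the paper}
Section~\ref{sec:coding} introduces the digits, and Section~\ref{sec:entropy} the entropy at a scale. Section~\ref{sec:arith} contains the arithmetic. Steps 2 and 3 are carried out in Sections~\ref{sec:poly} and~\ref{sec:LSI}. We prove the results on ergodicity in Section~\ref{sec:ergodicity} and Theorem~\ref{F} in Section~\ref{sec:integrals}. The letters $C,c$ denote positive constants that may change from line to line.

\section{Towers and digit systems}\label{sec:coding}

\subsection{Towers}\label{sec:towers}
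We replace $T$ by an even power that fixes the points of $\Sigma$ and all separatrices. This changes neither $\alpha$ nor $\cE$, and it makes the $\theta_i$ positive. On $W$, the map $B$ is now a power of a map with irreducible characteristic polynomial.

We recall the standard description of the flow \cite{Ve,Vi}. Let $I$ be a vertical segment issuing from $\Sigma$, whose other endpoint is joined to $\Sigma$ by a horizontal segment that does not cross $I$. The return map $\cR$ to $I$ is an exchange of intervals $I_a$ of periodic type, and every interval exchange of periodic type arises in this way. The classes $c_a$ of the return loops form a basis of $\Lambda_0$. The flow on $S_\omega$ has the Poincar\'e map
\begin{equation}\label{eq:skew}
(x,y)\mapsto(\cR x,\ y+\omega(c_a)),\qquad x\in I_a,\ y\in\Gamma.
\end{equation}

The towers of level $n$ are the Rokhlin towers of $\cR$ over the intervals $T^{-n}I_a$. A point $x$ lies in the tower with label $a_n=a_n(x)$, above a point $x^{(n)}$ of the base. The tower $a$ of level $n+1$ runs through the towers of level $n$ in the order given by a word $\zeta(a)$. The substitution $\zeta$ is primitive, and its matrix is $A$. Let $e_n(x)$ record $a_{n+1}$ and the position in $\zeta(a_{n+1})$ at which $x$ lies. Let $v(e_n)$ be the sum of the $c_b$ over the letters preceding this position. Then
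\[
Z_n=\sum_{k<n}A^kv(e_k).
\]
The floors of level $n$ correspond to the strings $(e_0,\dots,e_{n-1})$ and have length $\lambda^{-n}|I_{a_n}|$. Under Lebesgue measure, $(e_n)$ is therefore a Markov path in a primitive graph with vertices $a_n$. Given $a_n$, the point $x^{(n)}$ is independent of the floor.

\begin{lemma}\label{lem:full}
If $\lambda$ or $\lambda^{-1}$ is an eigenvalue on $W$, then $\fh(W)=1$.
\end{lemma}

\begin{proof}
These eigenvalues are simple, and their eigenvectors are horizontal and vertical holonomy. The horizontal holonomy of $Z_n(x)$ is the flow time from $x^{(n)}$ to $x$. Its vertical holonomy is $x^{(n)}-x$. Either one distinguishes the floors of a tower. So $(a_n,Z_n\bmod W^\perp)$ determines the floor, and the partition into floors has entropy $n\log\lambda+O(1)$.
\end{proof}

\subsection{Digit systems}

\begin{definition}
A \emph{digit system} consists of a lattice $\Lambda$, an automorphism $A$ of $\Lambda$, and an i.i.d.\ sequence $(\sigma_k,\xi_k)_{k\in\Z}$ with finitely many values, where $\xi_k\in\Lambda$. We require that the differences of two values of $\xi_0$ that can occur with the same value of $\sigma_0$ generate $\Lambda$. We call $\sigma=(\sigma_k)$ the \emph{side information}, and we put
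\[
Z_{[m,n)}=\sum_{m\le k<n}A^k\xi_k,\qquad h=\liminf_{n\to\infty}\tfrac1nH(Z_{[0,n)}\mid\sigma).
\]
\end{definition}

Let $B$ be the transpose of $A$, and write $\|x\|$ for the distance from $x\in\Lambda^*\otimes\R$ to $\Lambda^*$. Put $e(u)=e^{2\pi iu}$. Since the differences $v$ generate $\Lambda$, we have
\begin{equation}\label{eq:nondeg}
\sum_v|1-e(\langle x,v\rangle)|^2\ge c\|x\|^2,\qquad
\E\bigl|\E[e(\langle x,\xi_0\rangle)\mid\sigma_0]\bigr|^2\le e^{-c\|x\|^2}.
\end{equation}

\begin{lemma}\label{lem:coupling}
Let $\chi_0<\fh(W)\log\lambda$. There are $Q\ge1$ and a digit system on $(\Lambda_0,A^Q)$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Its image in $\Lambda_0/W^\perp$ has $h>Q\chi_0$.
\item For any law of $a_0$, the Markov path can be constructed from $(\sigma,\xi)$ and an independent variable $\vartheta$ so that $a_{nQ}$ and $Z_{nQ}-Z_{[0,n)}$ are functions of $(\sigma,\vartheta)$ for all $n$.
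\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varpi$ be the stationary law of $(a_n)$. Given $\eps>0$, choose $L_0$ so that the $L_0$-step transition law from every vertex dominates $(1-\eps)\varpi$. Put $Q=L_0+L$, with $L$ large. Divide each period of length $Q$ into a gap of $L_0$ steps followed by a block of $L$ steps.

Take independent marks $\kappa_j\in\{0,1\}$ with $\PP(\kappa_j=1)=1-\eps$, and independent stationary paths $\beta_j$ of length $L$. If $\kappa_j=1$, let the $j$th block be $\beta_j$. Otherwise, draw its first vertex from the residual part of the transition law and run the chain from there. Then fill the gap with the chain conditioned on its two end vertices. All these additional draws, and that of $a_0$, are made with $\vartheta$. Let $\sigma_j$ consist of $\kappa_j$ and the end vertices of $\beta_j$, and put $\xi_j=\kappa_jA^{L_0}Z_L(\beta_j)$. This gives (ii).

The paths of length $L$ from $a$ to $b$ are the occurrences of $a$ in $\zeta^L(b)$. For large $L$, the differences of $Z_L$ at consecutive occurrences include the classes of all first return loops to $I_a$. These classes generate $\Lambda_0$, because the rectangles over $I_a$ fill the surface. So we have a digit system.

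Finally, $\sigma_0,\dots,\sigma_{n-1}$, the gaps and the unmarked blocks have total entropy at most $Cn(1+L_0+\eps L)$, with $C$ independent of $\eps$ and $L$. Hence $h\ge Q\fh(W)\log\lambda-C(1+L_0+\eps L)$. Take $\eps$ small and then $L$ large.
\end{proof}

\section{Entropy at a scale}\label{sec:entropy}

\subsection{Definitions and basic properties}
Fix $D=\diag(\theta_1,\dots,\theta_d)$ with $\theta_1>\dots>\theta_d>1$, and put $\chi=\log\det D$. Let $G$ be a standard Gaussian vector, independent of everything else. Let $\gamma_s$ be the density of $D^sG$, and $\gamma=\gamma_0$. Consider a random vector $X$ with finitely many values and side information $\sigma$. Let $f_s$ be the density of $Y_s=X+D^sG$ given $\sigma$, and define
\[
H_s(X)=-\E\log f_s(Y_s),\quad \Delta_s(X)=H_{s+1}(X)-H_s(X),\quad J_s(X)=\E\bigl|\E[G\mid Y_s,\sigma]\bigr|^2 .
\]
We call $\Delta_s$ the \emph{defect} at scale $s$. Since $D^s\nabla\log f_s(Y_s)=-\E[G\mid Y_s,\sigma]$, the quantity $J_s\le d$ is a normalized Fisher information. De Bruijn's identity reads
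\begin{equation}\label{eq:deBruijn}
\partial_sH_s(X)=\sum_{i=1}^d\log\theta_i\;\E\bigl(\E[G_i\mid Y_s,\sigma]\bigr)^2 .
\end{equation}

\begin{lemma}\label{lem:basic}
The following properties hold.
\begin{enumerate}[label=(\alph*)]
\item Adding a summand that is independent of $X$ given $\sigma$ increases $H_s$ and decreases $\Delta_s$ and $J_s$. Also $\Delta_{s+k}(D^kX)=\Delta_s(X)$, and likewise for $J$.
\item $0\le\Delta_s\le\chi$, $J_{s+1}\le CJ_s$, and $cJ_{s+1}\le\Delta_s\le CJ_s$.
\item $H_s(X)\ge s\chi$. If $|D^{-n}X|\le C$, then $H_s(X)\le n\chi+O(1)$ for $s\le n$.
\item $|H_s(X)-H_s(X')|\le\sqrt d\,\sup|D^{-s}(X-X')|$.
\item $(\E\|\nabla f_0\|_1)^2\le J_0\le C(\E\|\nabla f_0\|_1)^{1/2}$.
\item If $n\ge0$, $|D^{-n}X|\le C$ and $H_0(X)\ge n\chi-C$, then $\PP(f_0(Y_0)>Me^{-n\chi})\le C'/\log M$ for all $M>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $Y_{s+1}=Y_s+V$ with $V$ an independent Gaussian. Then $\Delta_s$ is the mutual information $\mathbf I(V;Y_s+V\mid\sigma)$. So (a) follows from data processing and from the monotonicity of Fisher information under convolution. The same monotonicity and \eqref{eq:deBruijn} give (b). Part (c) holds because $G$ has positive entropy and Gaussians maximize entropy for given variances.

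For (d), take $s=0$ and differentiate along $X+u(X'-X)$. The derivative is the expectation of $(X'-X)\cdot\E[G\mid Y_0,\sigma]$, where $Y_0$ is formed from the interpolated vector. For (e), note that $\E\|\nabla f_0\|_1$ is the first absolute moment of $\E[G\mid Y_0,\sigma]$, whose third moment is bounded.

For (f), put $\mathcal V=\log(e^{n\chi}f_0(Y_0))$, so that $\E\mathcal V\le C$. We have $\E[e^{-\mathcal V}\gamma(D^{-n}Y_0)]=1$. Hence $\E\mathcal V^-\le1+\E|\log\gamma(D^{-n}Y_0)|=O(1)$, and so $\E\mathcal V^+=O(1)$.
\end{proof}

\subsection{Supercritical systems}

\begin{definition}
A digit system with a homomorphism $\pi\colon\Lambda\to\R^d$ is \emph{supercritical} if:
\begin{enumerate}[label=(\roman*)]
\item $A$ is a power of an automorphism $A_0$ with irreducible characteristic polynomial, the coordinates $\pi_i$ are eigenvectors of the transpose of $A_0$, and $\pi A=D\pi$;
\item $h>\chi$.
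\end{enumerate}
\end{definition}

In Sections~\ref{sec:arith}--\ref{sec:LSI} we fix such a system and write $X_{[m,n)}=\pi Z_{[m,n)}$. The pair formed by $D^kX_{[m,n)}$ and its side information has the same law as the pair for $X_{[m+k,n+k)}$. We refer to this as \emph{shifting}.

Supercriticality survives three operations.
\begin{itemize}
\item \emph{Projection.} Delete some, but not all, coordinates of $\pi$. This decreases $\chi$.
\item \emph{Thinning.} Delete the digits with $q\mid k$, and group the others into digits for $A^q$. The new entropy rate is at least $qh-H(\xi_0)$, which exceeds $q\chi$ for large $q$.
\item \emph{Erasure.} Replace $(\sigma_k,\xi_k)$ by $((\sigma_k,\rho_k),\rho_k\xi_k)$, where the $\rho_k\in\{0,1\}$ are independent with $\PP(\rho_k=1)=\tau$. The new rate is at least $h-(1-\tau)H(\xi_0)$, which exceeds $\chi$ for $\tau$ close to $1$.
\end{itemize}

\section{Arithmetic of frequencies}\label{sec:arith}

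Let $N$ be the rank of $\Lambda$. After scaling, each $\pi_i$ maps $\Lambda$ injectively into the ring of integers of a field of degree $N$. Taking norms gives Liouville's inequality $|\pi_i(z)|\ge c|z|^{-N}$ for $z\in\Lambda\setminus\{0\}$.

For $t\in\R^d$ put $x_t=\sum_it_i\pi_i$, so that $B^kx_t=x_{D^kt}$.

\begin{lemma}\label{lem:missing}
There are an eigenvalue $\beta$ of $B$ with $|\beta|>1$ and a linear map $\ell\colon\Lambda^*\otimes\R\to\C$ such that $\ell B=\beta\ell$ and $\ell(x_t)=0$ for all $t$. Moreover, $\ell$ maps $\Lambda^*$ injectively into the ring of integers of a field $K$ of degree $N$ containing $\beta$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the product of the moduli of the expanding eigenvalues of $A$. The sum $Z_{[0,n)}$ takes at most $Cn^N\mathcal M^n$ values, so $\log\mathcal M\ge h>\chi$. Hence the transpose of $A_0$ has an expanding eigenvalue other than those of the $\pi_i$. Let $\ell$ be a suitable multiple of the corresponding eigencoordinate.
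\end{proof}

The conjugates of $\ell$ are the other eigencoordinates. So the largest modulus of a conjugate of $\ell(z)$, its \emph{house}, is comparable to $|z|$. Again $|\ell(z)|\ge c|z|^{-N}$ for $z\in\Lambda^*\setminus\{0\}$.

Let $z_k=z_k(t)\in\Lambda^*$ be a nearest lattice point to $B^kx_t$. Then
\begin{equation}\label{eq:ell}
|\ell(z_k)|\le C .
\end{equation}
For fixed $q\ge1$, the \emph{carries} $z_{k+q}-B^qz_k$ belong to a finite set. A nonzero carry forces $\|B^kx_t\|^2+\|B^{k+q}x_t\|^2\ge c$.

\begin{lemma}\label{lem:count}
Given $q$, $C_1$ and $\eps>0$, there is an integer $R\ge2$ with the following property. For all large multiples $m$ of $q$, the set
\[
\Bigl\{t:\ |t|\le m,\ \sum_{m\le k<Rm,\ q\mid k}\|B^kx_t\|^2\le C_1m\Bigr\}
\]
meets at most $e^{\eps m}$ cells of the grid $D^{-m}\Z^d$.
\end{lemma}

\begin{proof}
We consider only carries with $q\mid k$. Suppose that $|t|,|t'|\le m$ and that $t,t'$ have the same carries in a window $[j,R_0j)$, where $j\ge m$ is a multiple of $q$. Put $z=z_j(t)-z_j(t')$. Then $|z|\le e^{Cj}$, while \eqref{eq:ell} at time $R_0j$ gives $|\ell(z)|\le C|\beta|^{-(R_0-1)j}$. If $R_0$ is a large constant, Liouville's inequality forces $z=0$. So $|D^m(t-t')|\le C$. Thus the carries in one window determine the cell up to $O(1)$ choices.

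A point of our set has at most $C_2m$ nonzero carries in $[m,Rm-q)$. Given a small $\eps_1$, choose $i_1$ with $\eps_1\sum_{i\le i_1}1/i>C_2$, and put $R=R_0^{i_1+2}$. For some $1\le i\le i_1$, the window $[R_0^im,R_0^{i+1}m)$ then contains at most $\eps_1m/i$ nonzero carries. The number of such patterns is at most
\[
\bigl(CiR_0^{i+1}/\eps_1\bigr)^{\eps_1m/i}\le\exp\bigl(C\eps_1\log(1/\eps_1)\,m\bigr),
\]
with $C$ independent of $i$ and $\eps_1$. Take $\eps_1$ small.
\end{proof}

We use the following consequence of the subspace theorem. It is \cite[Theorem~2]{Ev}, applied with the archimedean places and one distinguished place.

\begin{theorem}[Evertse]\label{thm:Evertse}
Let $K\subset\C$ be a number field, $p\ge1$ and $\eps>0$. There is $c>0$ such that all algebraic integers $y_1,\dots,y_p\in K$ with no vanishing nonempty subsum satisfy
\[
|y_1+\dots+y_p|\ge c\,\max_i|y_i|\ \prod_i|N_{K/\Q}(y_i)|^{-1}\ \bigl(\max_i\operatorname{house}(y_i)\bigr)^{-\eps}.
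\]
\end{theorem}

\begin{lemma}\label{lem:carries}
For every $M$ and all large $L$, we have $\sum_{0\le k<L}\|B^kx_t\|^2\ge M\log L$ whenever $1\le|t|\le e^{\sqrt L}$.
\end{lemma}

\begin{proof}
Put $w_k=z_{k+1}-Bz_k$. We claim that there is an integer $R$ with the following property. For every $r$, if $j$ is large and $1\le|t|\le e^j$, then more than $r$ of the carries $w_k$ with $j\le k<Rj$ are nonzero. The lemma follows from the claim, applied with $j=R^i\lceil\sqrt L\rceil$ in at least $\log L/(3\log R)$ disjoint windows.

Suppose that at most $r$ of these carries are nonzero. Write
\[
y=\ell(z_{Rj})=\beta^{(R-1)j}\ell(z_j)+\sum_{j\le k<Rj}\beta^{Rj-1-k}\ell(w_k).
\]
We have $|y|\le C$ by \eqref{eq:ell}, and $\operatorname{house}(y)\ge c\,\theta_d^{Rj}$. In particular $y\ne0$. Remove a maximal vanishing subsum. What remains is a sum of between $1$ and $r+1$ terms, with no vanishing subsum.

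Below, $C_1,C_2,c_1$ do not depend on $R$ or $r$, and $j$ is large. Every term has house at most $e^{C_1Rj}$. Since $\beta$ is a unit and $|z_j|\le e^{Cj}$, the product of the norms of the terms is at most $e^{C_2j}$.

If $R$ is large, one remaining term has modulus at least $e^{c_1Rj}$. Indeed, if the first term remains, this follows from Liouville's inequality for $z_j$. Otherwise some remaining term $\beta^u\ell(w_k)$ has house at least $c\,\theta_d^{Rj}/r$. Then $u\ge cRj$, and $|\ell(w_k)|\ge c$.

Theorem~\ref{thm:Evertse} now gives $|y|\ge c(r,\eps)\exp(c_1Rj-C_2j-\eps C_1Rj)$. With $R>4C_2/c_1$ and $\eps=c_1/(4C_1)$, this contradicts $|y|\le C$ for large $j$.
\end{proof}

\section{Polynomial decay of the defect}\label{sec:poly}

\subsection{Periods of invariant functions}
We first prove decay without a rate, by a version of the essential value argument \cite{Sch}.

\begin{proposition}\label{prop:qual}
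$J_0(X_{[0,n)})\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Let $\Omega$ be the space of sequences $w=(\sigma_k,\xi_k)_{k\ge0}$. Declare $(w,y)$ and $(w',y')$ in $\Omega\times\R^d$ equivalent if $\sigma=\sigma'$ and, for some $n$,
\[
\xi_k=\xi_k'\ \text{ for all }k\ge n,\qquad y+X_{[0,n)}(w)=y'+X_{[0,n)}(w').
\]
Call a bounded Borel function \emph{invariant} if it is constant on equivalence classes. Let $P\subset\R^d$ be the closed group of those $u$ such that $F(w,y+u)=F(w,y)$ almost everywhere for every invariant $F$. By convolution in $y$, it suffices to test functions that are uniformly Lipschitz in $y$.

The invariant functions are exactly those of the form $F_{\sigma_0}(\bar w,D^{-1}(y+\pi\xi_0))$, where $\bar w$ is the shifted sequence and each $F_{\sigma_0}$ is invariant. Therefore $DP=P$. Since $D^{-1}$ is a contraction, $P$ is a linear subspace. Since the $\theta_i$ are distinct, it is a coordinate subspace.

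We show that $P\ne\{0\}$ for every supercritical system. This implies $P=\R^d$. Otherwise the projection to $\R^d/P$ would be a supercritical system with the same invariant functions and no nonzero period.

\emph{An entropy gap.} By Liouville's inequality, the $e^{O(n)}$ values of $X=X_{[0,n)}$ are $e^{-Cn}$-separated, and $X$ determines $Z_{[0,n)}$. Put $L=C'n$, with $C'$ a large constant. Then $Y_{-L}$ determines $X$ with probability $1-o(1)$, and Fano's inequality gives $H_{-L}(X)\ge hn-L\chi-o(n)$. For fixed $m$, Lemma~\ref{lem:basic}(c) then gives
\[
H_{-m}(X)-H_{-L}(X)\le(L-m)\chi-(h-\chi)n+o(n).
\]
By \eqref{eq:deBruijn}, for large $n$ there is $s\le-m$ with $J_s(X)\le d-c$, where $c>0$ does not depend on $m$. After shifting, we obtain an interval $\mathcal B_m\subset[m,\infty)$ and $s_m\in[0,1)$ with $J_{s_m}(X_{\mathcal B_m})\le d-c$.

\emph{A period.} Let $(w,G)$ and $(w',G')$ be conditionally independent copies given $\sigma$, the digits outside $\mathcal B_m$, and $X_{\mathcal B_m}+D^{s_m}G$. Put $V_m=D^{s_m}G$ and $V_m'=D^{s_m}G'$. Then $(w,y+V_m)$ is equivalent to $(w',y+V_m')$, and $\E|G-G'|^2\ge2c$. Along a subsequence, the law of $(V_m,V_m')$ converges to a law that is not concentrated on the diagonal. Let $(u,u')$ be a point of its support with $u\neq u'$.

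Let $F$ be invariant and Lipschitz in $y$, and let $F_m$ be its conditional expectation given the first $m$ coordinates of $w$. These coordinates agree with those of $w'$ and are independent of $(V_m,V_m')$. Moreover, $w$ is independent of $V_m$, and $w'$ of $V_m'$. Martingale convergence therefore gives
\[
\E|F_m(w,y+V_m)-F_m(w,y+V_m')|\to0 .
\]
The functions $(v,v')\mapsto\E|F_m(w,y+v)-F_m(w,y+v')|$ are uniformly Lipschitz and converge to the corresponding function for $F$. Hence $F(w,y+u)=F(w,y+u')$ almost surely, for every $y$. So $0\ne u-u'\in P$.

\emph{Conclusion.} The variables $\E[G\mid G+X_{[0,n)},\sigma]$ do not change if we also condition on $(\xi_k)_{k\ge n}$. They thus form a reverse martingale, and converge in $L^2$ to a function of $(w,G)$ that is constant on equivalence classes. Since $P=\R^d$, the limit depends only on $w$. It is then both a conditional expectation of $G$ and independent of $G$, so it vanishes.
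\end{proof}

\subsection{Smoothing below the smallest digit}

\begin{lemma}\label{lem:below}
Fix $q$ for which thinning is supercritical. For every $\eps>0$ there is $R$ such that $H_0(X_{[m,Rm)})\ge(R\chi-3\eps)m$ for all large multiples $m$ of $q$.
\end{lemma}

\begin{proof}
We choose $R$ below and put $n=Rm$. Write $X_{[m,n)}=X'+X''$, where $X''$ contains the digits with $q\mid k$. Apply Proposition~\ref{prop:qual} to the thinned system. By Lemma~\ref{lem:basic}(a),(b), we get $\sum_{m\le s<n}\Delta_s(X')=o(m)$. Hence $H_m(X')\ge n\chi-o(m)$.

Let $\mathcal Q$ be the cell of the grid $D^m\Z^d$ that contains $X'$. It takes at most $Ce^{(n-m)\chi}$ values, and $H_m(X')\le H(\mathcal Q\mid\sigma)+m\chi+C$. So the variable $(n-m)\chi+\log\PP(\mathcal Q\mid\sigma)$ has mean at most $o(m)$, and its negative part has bounded mean. It is therefore at most $o(m)$ with probability $1-o(1)$. Restrict the conditional law of $X'$ to the cells for which this bound holds. We get a measure $\nu$, of expected mass $1-o(1)$, with $\|\nu*\gamma_m\|_\infty\le e^{-n\chi+o(m)}$. Modulation and Plancherel's theorem give, for every cell $\mathcal Q^*$ of $D^{-m}\Z^d$,
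\[
\int_{\mathcal Q^*}|\hat\nu|^2\le C\|\nu*\gamma_m\|_2^2\le e^{-n\chi+o(m)}.
\]

Let $\eta$ be the conditional law of $X''$. It is independent of $\nu$. By \eqref{eq:nondeg}, $\E|\hat\eta(t)|^2\le e^{-c\mathcal W(t)}$, where $\mathcal W(t)$ is the sum in Lemma~\ref{lem:count}. Thus
\[
\E\|\nu*\eta*\gamma\|_2^2\le e^{-n\chi+o(m)}\sum_{\mathcal Q^*}\sup_{t\in\mathcal Q^*}e^{-c\mathcal W(t)-|t|^2}.
\]
A unit cube meets $O(e^{m\chi})$ cells. So the points with $|t|>m$ or $c\mathcal W(t)>m\chi$ contribute $O(1)$ to the sum. If $R$ is given by Lemma~\ref{lem:count} with $C_1=\chi/c$, the other points contribute at most $e^{\eps m}$.

With probability $1-o(1)$, the measure $\nu$ therefore has mass $1-o(1)$ and satisfies $\|\nu*\eta*\gamma\|_2^2\le e^{-n\chi+2\eps m}$. A probability density $f$ has entropy at least $-\log\|f\|_2^2$, and every mixture of translates of $\gamma$ has positive entropy. Concavity of entropy gives $H_0(X_{[m,n)})\ge(1-o(1))(n\chi-2\eps m)$.
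\end{proof}

\begin{proposition}\label{prop:poly}
There is $c>0$ such that $J_0(X_{[0,n)})\le Cn^{-c}$.
\end{proposition}

\begin{proof}
Write $\mu_{\mathcal B}$ for the conditional law of $X_{\mathcal B}$. Choose $\hat\psi\in C_c^\infty(\R^d\setminus\{0\})$ with $\sum_{j\in\Z}\hat\psi(D^jt)=1$ for $t\ne0$. Choose $\hat\Psi\in C_c^\infty(\R^d\setminus\{0\})$ equal to $1$ on $\supp\hat\psi$. We can write $\Psi=\sum_iK_i*\partial_i\gamma$ with Schwartz functions $K_i$. So Lemma~\ref{lem:basic}(e) gives $\E\|\Psi*\mu_{\mathcal B}\|_1\le CJ_0(X_{\mathcal B})^{1/2}$.

By Lemmas~\ref{lem:below} and \ref{lem:basic}(c), the defects of $X_{[m,Rm)}$ at the scales $0\le s<m/2$ add up to at most $4\eps m$. Hence $J_s(X_{[m,Rm)})\le C\eps$ for some integer $s\in[1,m/2+1]$. Fix $\eps$ small. After shifting, for every large multiple $m$ of $q$ there is an interval $\mathcal B\subset[m/3,Rm)$ with $\E\|\Psi*\mu_{\mathcal B}\|_1\le1/2$.

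The interval $[\sqrt n,n/2)$ contains $c\log n$ disjoint intervals of this kind. Their conditional laws are independent, and $\psi=\psi*\Psi*\dots*\Psi$. So $\E\|\psi*\mu_{\mathcal B}\|_1\le Cn^{-c}$ for every interval $\mathcal B\supset[\sqrt n,n/2)$.

Define $\psi_j$ by $\hat\psi_j=\hat\psi\circ D^j$. Shifting gives $\E\|\psi_j*\mu_{[0,n)}\|_1\le Cn^{-c}$ for $|j|\le\sqrt n$. Also $\nabla\gamma=\sum_j\nabla\gamma*\psi_j$, with $\|\nabla\gamma*\psi_j\|_1\le Ce^{-c|j|}$. It follows that $\E\|\nabla\gamma*\mu_{[0,n)}\|_1\le Cn^{-c}\log n$. Apply Lemma~\ref{lem:basic}(e).
\end{proof}

\section{Summability of the defect}\label{sec:LSI}

\begin{theorem}\label{thm:defect}
For a supercritical system there are $\delta_j\ge0$ with $\sum_j\delta_j<\infty$ such that
\[
\Delta_0(X_{[-m,j)})\le\delta_j+C\theta_d^{-m}\qquad(m,j\ge0).
\]
\end{theorem}

\subsection{Differentiating in the erasure parameter}
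Fix $0<\tau_0<\tau_1<1$ such that erasure with parameter $\tau_0$ is supercritical. Put $n_i=2^{2^i}$, fix a large index $i_*$, and let
\[
X=\sum_{-n_{i_*}\le k<0}\rho_kD^k\pi\xi_k,\qquad \PP(\rho_k=1)=\tau,
\]
with side information $(\sigma,\rho)$. We abbreviate $H_s=H_s(X)$, and so on. All constants in this section are independent of $i_*$ and of $\tau\in[\tau_0,\tau_1]$. Increasing $\tau$ adds conditionally independent summands. So Proposition~\ref{prop:poly}, applied at $\tau_0$, gives $c_0\in(0,1)$ with
\begin{equation}\label{eq:apriori}
\Delta_s\le C|s|^{-c_0}\qquad\text{for integers }-n_{i_*}\le s<0 .
\end{equation}

Let $m_k(s)$ be the mutual information $\mathbf I(\xi_k;Y_s\mid\sigma,\rho)$, computed conditionally on $\rho_k=1$. It decreases with $s$. It also equals the change in $H_s$ when $\rho_k$ is switched from $0$ to $1$. Therefore
\[
\partial_\tau H_s=\sum_km_k(s).
\]

\begin{proposition}\label{prop:key}
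For every $M$ there is $i_0$ such that, for $i_0<i\le i_*$ and $n=n_i$,
\[
H_{-\sqrt n}-H_{-n}\le\frac{1+\partial_\tau H_{-n}}{M\log n}.
\]
\end{proposition}

\begin{proof}
Put $\mathcal D=H_{-\sqrt n}-H_{-n}$, $\mathcal I=\partial_\tau H_{-n}$ and $L=\lfloor n^{c_0/5}\rfloor$. Cut $[-n,-\sqrt n]$ into consecutive windows $[a,b]$ of length $L$, the last of which may be shorter. We write $\sum_{[a,b]}$ for a sum over the windows. For one window, put
\[
Y_a=X+D^aG,\qquad Y_b=Y_a+V,\qquad V=(D^{2b}-D^{2a})^{1/2}G',
\]
where $G'$ is another standard Gaussian. Define
\[
\iota=\log f_a(Y_a)-\log f_b(Y_b),\qquad F=(\iota-1)^+ .
\]
Then $\E\iota=H_b-H_a$ and $\E e^{-\iota}=1$. So $H_b-H_a=\E(e^{-\iota}-1+\iota)$, and the integrand is nonnegative. For every $K\ge2$ it is at most $7K(e^{-\iota/2}-1)^2+4F^2/K$. Hence
\begin{equation}\label{eq:split}
\mathcal D\le7K\sum_{[a,b]}\E(e^{-\iota/2}-1)^2+\frac4K\sum_{[a,b]}\E F^2 .
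\end{equation}
The integrand is at least $1/e$ when $\iota>1$. So \eqref{eq:apriori} also gives, for large $n$,
\begin{equation}\label{eq:rare}
\PP(F>0)\le e(H_b-H_a)\le n^{-c_0/5}.
\end{equation}

\smallskip
\emph{Step 1: the bulk.} Put $u=\sqrt{f_a}$, and let $V'$ be an independent copy of $V$. Convexity of the squared Hellinger distance and Plancherel's theorem give
\[
\E(e^{-\iota/2}-1)^2\le\E\|u-u(\cdot+V-V')\|_2^2\le C\,\E\int|\hat u(t)|^2\min(1,|D^bt|^2)\,dt .
\]
The region $|D^{b+L}t|<1$ contributes $O(\theta_d^{-2L})$. Since $\E\int|\hat u|^2|D^at|^2\le CJ_a\le C$, the region $|D^at|>e^{\sqrt L}$ contributes $O(e^{-2\sqrt L})$. For every other $t$ there is an integer $j\in[a,b+L]$ with $1\le|D^jt|\le e^{\sqrt L}$. For any given $M'$ and large $n$, Lemma~\ref{lem:carries} then yields
\[
\sum_{a\le k<a+3L}\|B^kx_t\|^2\ge M'\log L .
\]
All these indices $k$ occur in $X$, because $3L\le\sqrt n$.

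Let $f_a^{(k)}$ be the density obtained by setting $\rho_k=0$. It does not depend on $\sigma_k$. Given the side information and $\rho_k=1$, the density $f_a$ is a mixture of translates of $f_a^{(k)}$, with weights bounded below. Relative entropy dominates squared Hellinger distance. So $m_k(a)$ is at least $c$ times the expected squared Hellinger distance between $f_a^{(k)}$ and its translate by $D^k\pi v$, for each difference $v$ in \eqref{eq:nondeg}. Convolution decreases this distance, so the same bound holds with $f_a$ in place of $f^{(k)}_a$. By \eqref{eq:nondeg},
\[
m_k(-n)\ge m_k(a)\ge c\,\E\int|\hat u(t)|^2\|B^kx_t\|^2\,dt .
\]
Each $k$ belongs to at most three of the intervals $[a,a+3L)$. We conclude that
\begin{equation}\label{eq:bulk}
\sum_{[a,b]}\E(e^{-\iota/2}-1)^2\le\frac{C\mathcal I}{M'\log n}+Cne^{-\sqrt L}.
\end{equation}

\smallskip
\emph{Step 2: the tail.} The variable $F$ is a function of the independent variables $(\sigma_k,\rho_k,\xi_k)$, $G$ and $G'$. Let $\iota^{(k)}$ be the value of $\iota$ when $\rho_k$ is replaced by $0$. It does not depend on the $k$th triple. Each triple satisfies a logarithmic Sobolev inequality with a uniform constant, because its atoms have mass bounded below. We combine this with the Gaussian inequality and tensorization \cite[Chapter~5]{Le}, and obtain
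\[
\Ent(F^2)\le C\sum_k\E(\iota-\iota^{(k)})^2+C\,\E|\nabla_{G,G'}\iota|^2 .
\]
Here $\Ent(F^2)=\E[F^2\log(F^2/\E F^2)]$. By Jensen's inequality and \eqref{eq:rare}, the left side is at least $c\log n\cdot\E F^2$. The gradient term is at most $C(J_a+J_b)$. By Lemma~\ref{lem:basic}(b), its sum over the windows is at most $C(\mathcal D+1)$.

We claim that
\begin{equation}\label{eq:telescope}
\sum_{[a,b]}\E(\iota-\iota^{(k)})^2\le Cm_k(-n).
\end{equation}
We may condition on $\rho_k=1$. Realize the variables $Y_s$, for all endpoints $s$ of windows, on one space by adding independent Gaussians in succession. Let $p$ be the law of $\xi_k$ given $\sigma_k$, and let $p_s$ be its law given $(Y_s,\sigma,\rho)$. Then $p_s$ is a martingale as $s$ decreases, and Bayes' formula gives
\[
\iota^{(k)}-\iota=\log\frac{p_a(\xi_k)}{p_b(\xi_k)}.
\]
Let $U$ be a convex function on $(0,1]$ with $U''(x)=(1+\log(1/x))/x$. It is bounded, and
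\begin{equation}\label{eq:Bregman}
U(x)-U(y)-U'(y)(x-y)\ge\tfrac12x\log^2(x/y).
\end{equation}
To see this, put $r=|\log(x/y)|$. If $x>y$, the left side is at least $x\int_0^r(1-e^{-z})(1+z)\,dz$. If $x<y$, it is at least $x\int_0^r(e^z-1)\,dz$. Both integrands are at least $z$.

Given $(Y_a,Y_b,\sigma,\rho)$, the digit $\xi_k$ has law $p_a$. The linear term in \eqref{eq:Bregman} has mean zero, by the martingale property. Thus
\[
\E(\iota-\iota^{(k)})^2\le2\,\E\sum_v\bigl(U(p_a(v))-U(p_b(v))\bigr),
\]
where $v$ runs over the support of $p$. Sum over the windows, and apply Jensen's inequality at the last endpoint. The left side of \eqref{eq:telescope} is then at most
\[
2\,\E\sum_v\bigl(U(p_{-n}(v))-U(p(v))\bigr)\le C\,\E|p_{-n}-p|^2\le Cm_k(-n).
\]
The first inequality holds because $U$ is bounded and is smooth near the finitely many values $p(v)$. The second is Pinsker's inequality. This proves \eqref{eq:telescope}, and hence
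\begin{equation}\label{eq:tail}
\sum_{[a,b]}\E F^2\le\frac{C(\mathcal I+\mathcal D+1)}{\log n}.
\end{equation}

Insert \eqref{eq:bulk} and \eqref{eq:tail} into \eqref{eq:split}. Choose $K$ large in terms of $M$, then $M'$ large in terms of $K$, and finally $n$ large.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:defect}}
Take $M=2/(\tau_1-\tau_0)$, with $i_0$ as in Proposition~\ref{prop:key}. Put $r_i=M\log n_i$, so that $r_{i+1}=2r_i$, and define
\[
y_i(\tau)=-H_{-n_i}-\sum_{i_0<j\le i}r_j^{-1}.
\]
Proposition~\ref{prop:key} says that $y_i'\le-r_i(y_i-y_{i-1})$ for $i_0<i\le i_*$. By Lemma~\ref{lem:basic}(c), $y_i\le n_i\chi$. Now consider
\[
\bar y_i(\tau)=n_{i_0}\chi+\chi\sum_{i_0<j\le i}c_{ij}\,n_je^{-r_j(\tau-\tau_0)},\qquad c_{ij}=\prod_{j<l\le i}\frac{r_l}{r_l-r_j}\le4 .
\]
These functions satisfy $\bar y_i'=-r_i(\bar y_i-\bar y_{i-1})$ and $\bar y_i(\tau_0)\ge n_i\chi$. By induction on $i$, we get $y_i\le\bar y_i$ on $[\tau_0,\tau_1]$. Since $n_je^{-r_j(\tau_1-\tau_0)}=1/n_j$, it follows that $H_{-n_{i_*}}\ge-C$ at $\tau=\tau_1$. Entropy increases with $\tau$, so this also holds at $\tau=1$.

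Together with Lemma~\ref{lem:basic}(c), we have shown for $n=n_{i_*}$ that
\[
\sum_{j=1}^n\Delta_0(X_{[j-n,j)})=H_0(X_{[-n,0)})-H_{-n}(X_{[-n,0)})\le C,
\]
with $C$ independent of $i_*$. Put $\delta_j=\inf_m\Delta_0(X_{[-m,j)})$. Then $\sum_j\delta_j<\infty$. The digits below $-m$ contribute $O(\theta_d^{-m})$ to the sum, so Lemma~\ref{lem:basic}(d) completes the proof.\qed

\section{Ergodicity}\label{sec:ergodicity}

Let $\omega$ satisfy the hypotheses of Theorem~\ref{A}, and apply Lemma~\ref{lem:coupling} with $\chi_0=\alpha(\omega)\log\lambda$. The image of the digit system in $\Lambda_0/W^\perp$ is supercritical for $\pi=(\pi_i)$. In Sections~\ref{sec:lower} and~\ref{sec:proofA}, the symbols $A$, $B$, $D$ and $\chi$ refer to $T^Q$.

\subsection{From the leading terms to $\omega$}\label{sec:lower}

\begin{proposition}\label{prop:UI}
$H_0(\omega Z_{[0,n)})\ge n\chi-C$ for all $n\geq0$.
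\end{proposition}

\begin{proof}
There is $\kappa\in(\theta_d^{-1},1)$ with $|B^l(\omega_i-\pi_i)|\le C(\kappa\theta_i)^l$ for all $i$ and $l\geq0$. Hence
\[
|D^{-k}(\omega-\pi)Z_{[0,k+j)}|\le C\kappa^k\theta_1^j .
\]
This is exponentially small in $k$ when $j\le c_1k$, for a small constant $c_1$. For $0\le k<n$, take $j=\min(n-k,\lfloor c_1k\rfloor)$. Lemma~\ref{lem:basic}(a),(d) and Theorem~\ref{thm:defect} give
\[
\Delta_k(\omega Z_{[0,n)})\le\Delta_k(\omega Z_{[0,k+j)})\le\Delta_0(X_{[-k,j)})+Ce^{-ck}\le\delta_j+Ce^{-ck}.
\]
Each value of $j$ occurs for a bounded number of $k$. Thus $H_n-H_0\le C$, and $H_n\ge n\chi$.
\end{proof}

\begin{proposition}\label{prop:kill}
Let $\mu_n$ be the law of $\omega Z_{[0,n)}$ given $\sigma$. Suppose that $\hat g\in C_c^\infty(\R^d)$ has support disjoint from $\cE(\omega)$. Then $\E\|g*\mu_n\|_1\to0$.
\end{proposition}

\begin{proof}
The expression decreases with $n$, so we may take $n$ to be a multiple of the thinning parameter $q$. Write $\mu_n=\nu*\eta$, where $\eta$ comes from the digits with $q\mid k$. By \eqref{eq:nondeg},
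\[
\E|\hat\eta(t)|^2\le\exp\Bigl(-c\sum_{0\le k<n,\ q\mid k}\|B^k(t\cdot\omega)\|^2\Bigr).
\]
Suppose that the infinite series converges at $t$. Then the carries eventually vanish. So $B^{qk}(t\cdot\omega-z)\to0$ for some lattice point $z$, which means that $t\in\cE(\omega)$. By Dini's theorem, $\eps_n=\sup_{t\in\supp\hat g}\E|\hat\eta(t)|^2$ tends to $0$.

Write $g=g_1*\gamma$, with $g_1$ a Schwartz function. Split $\nu*\gamma=f'+f''$, where $f'$ is the restriction to the set on which $\nu*\gamma\le Me^{-n\chi}$. Apply Proposition~\ref{prop:UI} and Lemma~\ref{lem:basic}(f) to the thinned system. They give $\E\|f''\|_1\le C/\log M$. Since $\eta$ and $f'$ are independent, Plancherel's theorem gives
\[
\E\|g_1*\eta*f'\|_2^2\le C\eps_nMe^{-n\chi}.
\]
The function $g_1*\eta*f'$ has $L^1$ norm $o(1)$ outside an ellipsoid of volume $Ce^{n\chi}$. By the Cauchy--Schwarz inequality,
\[
\E\|g*\mu_n\|_1\le C\sqrt{\eps_nM}+o(1)+C/\log M .
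\]
Let $n\to\infty$ and then $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}\label{sec:proofA}
It suffices to consider the map \eqref{eq:skew}. If $s\in E^s$, then $u(x)=\lim_ns(Z_n(x))$ exists and is bounded. For almost every $x$, the points $x$ and $\cR x$ are consecutive in the towers of all large levels. Hence
\begin{equation}\label{eq:cob}
u(\cR x)-u(x)=s(c_a),\qquad x\in I_a .
\end{equation}
If $t\cdot\omega-s$ is integral and $t\notin\Gamma^\perp$, then $e(t\cdot y-u(x))$ is a nonconstant invariant function. This proves necessity.

Conversely, suppose that $\cE(\omega)=\Gamma^\perp$. This is a discrete subgroup of $\R^d$. Let $F$ be a bounded invariant function on $I\times\Gamma$. Using a Borel section of $\R^d\to\R^d/\Gamma$, extend it to an invariant function on $I\times\R^d$. For every level $l$,
\[
F(x,y)=F\bigl(x^{(l)},\,y-\omega Z_l(x)\bigr).
\]

Let $g$ be as in Proposition~\ref{prop:kill}, and put $F_g(x,\cdot)=F(x,\cdot)*g$. Take $l=nQ$, and construct the path as in Lemma~\ref{lem:coupling}(ii). Given $\sigma$, $\vartheta$ and $x^{(l)}$, the law of $\omega Z_l$ is a translate of $\mu_n$. Therefore
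\[
\Bigl|\frac1{|I|}\int_IF_g(x,y)\,dx\Bigr|\le\|F\|_\infty\,\E\|g*\mu_n\|_1\to0 .
\]
The same argument applies to any floor of level $mQ$ in place of $I$. Conditioning on the floor restarts the chain and replaces $\omega$ by $\omega\circ A^m$. This class has the same leading space, the same exponents and the same set $\cE$. So $F_g(\cdot,y)$ has integral zero on every floor. The floors generate the Borel sets, and hence $F_g=0$ almost everywhere.

Taking a countable family of functions $g$, we find that for almost every $x$ the distributional Fourier transform of $F(x,\cdot)$ is supported on $\Gamma^\perp$. Since $F$ is bounded and $\Gamma^\perp$ is discrete, the transform is a sum of point masses. So $F(x,\cdot)$ is $\Gamma$-periodic. By Fubini's theorem, the original function on $I\times\Gamma$ depends only on $x$. It is constant because $\cR$ is ergodic.\qed

\subsection{Proof of Theorem~\ref{B}}
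Here $D$ and $\chi=\alpha(\omega)\log\lambda$ refer to $T$, and we use no side information. The group $\Gamma$ is closed, spans $\R^d$ and satisfies $D\Gamma=\Gamma$. So $\Gamma=\R^d$.

Suppose that the flow is ergodic. Choose $x$ uniformly in some $I_a$, and put $y=-G$. The $\sigma$-algebras generated by $(x^{(n)},y-\pi Z_n(x))$ decrease. Their intersection consists of invariant sets, so it is trivial. Thus $\E[G\mid G+\pi Z_n]\to0$ in $L^2$. Under each of these initial laws we therefore have $\Delta_0(\pi Z_n)\le\eps_n$, where $\eps_n\to0$.

Now choose $x$ uniformly in $I$. The defect is a mutual information, and it increases when we condition on $e_0,\dots,e_{k-1}$. The Markov property then gives $\Delta_k(\pi Z_n)\le\eps_{n-k}$ for $1\le k<n$. Hence
\[
n\chi\le H_n(\pi Z_n)\le H_0(\pi Z_n)+o(n)\le H(Z_n\bmod W^\perp)+o(n).
\]
So $\alpha(\omega)\le\fh(W)$.\qed

\subsection{Applications}
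The matrix of $A$ in the basis $(c_a)$ is primitive. So $\lambda$ is simple and is the only eigenvalue of maximal modulus. The asymptotic cycle $\sum_a|I_a|c_a$ is its eigenvector.

\begin{proof}[Proof of Theorem~\ref{C}]
Put $W=H^1(S,\Q)$, so that $\fh(W)=1$. The eigenvalues on $W$ are real, and none has modulus one. Since $T$ fixes the points of $\Sigma$, the map $B$ is the identity on a rational complement of $W$ in $H^1(S_0,\Q)$. Gaussian elimination in an eigenbasis shows that $\omega$ is simply expanding with leading space $W$. Zero drift means that the $\lambda$-components vanish. So $\theta_1<\lambda$, and $\alpha(\omega)<1$ when $d=1$.

Let $t\cdot\omega=z+s$, with $z$ integral and $s\in E^s$. The $\lambda$-component of $z$ vanishes. By Galois conjugation, so does its whole $W$-component. Thus $B^n(t\cdot\omega)$ is bounded, and $t=0$. So $\cE(\omega)=\Gamma^\perp=\{0\}$. Hence $\Gamma=\R^d$, and Theorem~\ref{A} applies.
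\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
By \cite[Lemma~3.2]{CF}, the function $\varphi$ is cohomologous to a function of zero mean that is affine, with a common slope, on each exchanged interval. By \cite[Theorem~3.4]{CF}, the skew product is ergodic if this slope is nonzero.

Otherwise we have a step function of zero mean, that is, a class of zero drift in $H^1(S_0,\R)$. The polynomial $P$ is the characteristic polynomial on $H^1(S,\R)$, so the corresponding map is irreducible and pinching. If the class has an expanding component, Theorem~\ref{C} applies. If not, it is the sum of a fixed class and a stable class, and the stable class is a coboundary by \eqref{eq:cob}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{E}]
An irreducible polynomial of odd degree greater than one has no pair of opposite roots and no pair of reciprocal roots. So the eigenvalues on $W$ have distinct moduli, and all these moduli are less than $\lambda$. Their product is $1$, and one of them is $\lambda^{-1}$. Hence at least two are expanding. Every eigencomponent of the rational class $\omega$ is nonzero. So $\omega$ is simply expanding, and $0<\alpha(\omega)<1=\fh(W)$.

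Let $t\omega=z+s$, with $z$ integral and $s\in E^s$. The ratios of the eigencomponents of $z$ in $W$ to those of $\omega$ are the conjugates of one element of a field of prime degree. At two expanding eigenvalues this ratio equals $t$, so $t$ is rational. Then $s$ is a rational vector in $E^s$, so $s=0$. Thus $\cE(\omega)=\Gamma^\perp$, and Theorem~\ref{A} applies.
\end{proof}

\section{Ergodic integrals}\label{sec:integrals}

For $r\ge1$, let $N_j(x)$ be the number of times $0\le i<j$ at which the $i$th Birkhoff sum of the cocycle in \eqref{eq:skew} has sup norm at most $r$. Write $\alpha=\alpha(\omega)$.

\begin{lemma}\label{lem:visits}
Under the hypotheses of Theorem~\ref{A}, the variables $\log(N_j/j^{1-\alpha})$, $j\geq1$, form a tight family on $I$.
\end{lemma}

\begin{proof}
\emph{Lower bound.} For large $j$, let $n$ be the largest level whose towers have height at most $j$. Sort the floors of level $n$ according to their tower and the unit cube that contains $\omega Z_n$. There are at most $C\lambda^{n\alpha}$ classes. If $N_j<u$ at some point of a floor, then this floor is among the top $u$ floors of its class. Hence $\PP(N_j<u)\le Cu\lambda^{n\alpha-n}\le Cu\,j^{\alpha-1}$.

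\emph{Upper bound.} Given $K\geq1$, choose a multiple $n$ of $Q$ with $\lambda^n$ comparable to $Kj$. With probability $1-O(1/K)$, the first $j$ iterates of $x$ stay in its tower of level $n$. In that case $N_j(x)\le C\lambda^np(x)$, where $p(x)$ is the measure of the set of $x'$ with $|\omega Z_n(x')-\omega Z_n(x)|_\infty\le r$.

Let $f$ be the density of $\omega Z_n+G$, with no side information. On the event $|G|\le1$, which is independent of $x$, we have $p(x)\le C_rf(\omega Z_n(x)+G)$. Conditioning decreases entropy, so Lemma~\ref{lem:coupling}(ii) and Proposition~\ref{prop:UI} show that $f$ has entropy at least $n\alpha\log\lambda-C$. Lemma~\ref{lem:basic}(f) gives $\PP(p>M\lambda^{-n\alpha})=O(1/\log M)$. Thus $N_j\le CM(Kj)^{1-\alpha}$ outside a set of probability $O(1/K+1/\log M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{F}]
The lower bound shows that the flow is conservative. Let $f_0$ be the indicator function of the flow box over $I\times(\Gamma\cap[-1,1]^d)$, normalized so that $\mu(f_0)=1$. Put $\Phi_t=t^{\alpha-1}\int_0^tf_0\circ\phi_s\,ds$. The asymptotic formula is then Hopf's ratio ergodic theorem \cite{Aa}.

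For tightness, it suffices to consider starting points in the flow box over $I\times\mathcal K$, with $\mathcal K\subset\Gamma$ compact. Return times to $I$ are bounded above and below. So the integral of $f_0$ is at most $CN_{\lceil Ct\rceil}$, for a suitable $r$. In the other direction, $N_{\lfloor ct\rfloor}$ is at most a constant times the integral of the indicator function of a larger flow box. By Hopf's theorem, that integral is almost surely asymptotic to a constant multiple of the integral of $f_0$. Now apply Lemma~\ref{lem:visits}.
\end{proof}

\appendix

\section{Examples}\label{sec:examples}

Take a chain of $2g$ curves on a closed surface of genus $g$. Let $T$ be the product of the positive Dehn twists in the odd curves and the negative Dehn twists in the even curves. By Thurston's construction \cite{Th}, $T$ is a linear pseudo-Anosov map of a translation surface, which is affinely equivalent to the double regular $(2g+1)$-gon. Its characteristic polynomial on $H^1(S,\R)$ is
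\[
\prod_{k=1}^g\bigl(x^2-(2+\mu_k^2)x+1\bigr),\qquad\mu_k=2\cos\frac{k\pi}{2g+1}.
\]
The roots are positive and distinct.

\subsection{Example: real extensions in genus five}
For $g=5$, the numbers $\mu_k^2$ are Galois conjugate. The norm of $\mu_1^2+4$ is $5741$, which is not a square. So $T$ is irreducible and pinching. Its expanding eigenvalues are approximately
\[
\lambda=5.50,\quad4.61,\quad3.42,\quad2.24,\quad1.33 .
\]
By Theorem~\ref{C}, every class of zero drift in $H^1(S,\R)\setminus E^s$ defines an ergodic $\R$-extension. The $\R^2$-extension by the eigenvectors for $3.42$ and $1.33$ is ergodic as well. By Theorem~\ref{B}, the one by the eigenvectors for $4.61$ and $1.33$ is not. For a generic class of zero drift, the extension by all its expanding eigencomponents is also non-ergodic. So the ergodicity of such a class cannot be read off from a self-similar extension.

\subsection{Example: $\Z$-covers of the double heptagon}
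For $g=3$, the characteristic polynomial factors as
\[
(x^3-6x^2+5x-1)(x^3-5x^2+6x-1).
\]
The stretch factor $\lambda\approx5.049$ is a root of the first factor. Maps with vanishing Sah--Arnoux--Fathi invariant on this surface were found by Arnoux and Schmidt \cite{AS}. The second factor has the roots $3.247$, $1.555$ and $\lambda^{-1}$, approximately, and it defines the three-dimensional space $W$ of Corollary~\ref{E}.

Every primitive integral class in $W$ therefore defines an unramified $\Z$-cover on which the flow is ergodic. The map $T$ does not lift to any of these covers. The diffusion exponent is $\alpha\approx\log3.247/\log5.049\approx0.727$, and by Theorem~\ref{F} ergodic integrals have order $t^{1-\alpha}$, with $1-\alpha\approx0.273$.

\begin{thebibliography}{99}

\bibitem{Aa} J.~Aaronson, \emph{An introduction to infinite ergodic theory}, Amer. Math. Soc., 1997.

\bibitem{ABT} F.~Argentieri, P.~Berk, and F.~Trujillo, \emph{Ergodicity of skew-products over typical IETs}, arXiv:2405.07645.

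\bibitem{AS} P.~Arnoux and T.~A. Schmidt, \emph{Veech surfaces with nonperiodic directions in the trace field}, J. Mod. Dyn. \textbf{3} (2009).

\bibitem{ACRT} M.~Artigiani, R.~Castorrini, D.~Ravotti, and Y.~Tumarkin, \emph{Maharam-Pollicott-Ruelle resonances and self-similar translation flows on Abelian covers}, arXiv:2607.11482.

\bibitem{BFRT} H.~Bruin, C.~Fougeron, D.~Ravotti, and D.~Terhesiu, \emph{On asymptotic expansions of ergodic integrals for $\Z^d$-extensions of translation flows}, preprint, 2024.

\bibitem{CR} J.~Chaika and D.~Robertson, \emph{Ergodicity of skew products over linearly recurrent IETs}, J. Lond. Math. Soc. \textbf{100} (2019).

\bibitem{CFMZ1} G.~Cheng, X.~Fang, X.~Ma, and H.~Zhang, \emph{Absolute continuity and sharp $L^r$ thresholds for rational Bernoulli convolutions}, arXiv:2612.33422.

\bibitem{CFMZ2} G.~Cheng, X.~Fang, X.~Ma, and H.~Zhang, \emph{Absolute continuity and sharp integrability thresholds for algebraic Bernoulli convolutions outside the Salem case}, arXiv:2612.39357.

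\bibitem{CF} J.-P. Conze and K.~Fr\k{a}czek, \emph{Cocycles over interval exchange transformations and multivalued Hamiltonian flows}, Adv. Math. \textbf{226} (2011); arXiv:1003.1808.

\bibitem{DS} H.~T. Do and T.~A. Schmidt, \emph{New infinite families of pseudo-Anosov maps with vanishing Sah--Arnoux--Fathi invariant}, J. Mod. Dyn. \textbf{10} (2016).

\bibitem{Ev} J.-H. Evertse, \emph{On sums of $S$-units and linear recurrences}, Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{FU} K.~Fr\k{a}czek and C.~Ulcigrai, \emph{Non-ergodic $\Z$-periodic billiards and infinite translation surfaces}, Invent. Math. \textbf{197} (2014).

\bibitem{FU2} K.~Fr\k{a}czek and C.~Ulcigrai, \emph{On the asymptotic growth of Birkhoff integrals for locally Hamiltonian flows and ergodicity of their extensions}, arXiv:2112.05939.

\bibitem{Ha} U.~Hamenst\"adt, \emph{Typical and atypical properties of periodic Teichm\"uller geodesics}, arXiv:1409.5978.

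\bibitem{Ho} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014).

\bibitem{HW} P.~Hubert and B.~Weiss, \emph{Ergodicity for infinite periodic translation surfaces}, Compos. Math. \textbf{149} (2013).

\bibitem{Ki} S.~Kittle, \emph{Absolute continuity of self similar measures}, arXiv:2103.12684.

\bibitem{KK} S.~Kittle and C.~Kogler, \emph{On absolute continuity of inhomogeneous and contracting on average self-similar measures}, arXiv:2409.18936.

\bibitem{KKMPSU} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D. Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke, \emph{Reed--Muller codes achieve capacity on erasure channels}, IEEE Trans. Inform. Theory \textbf{63} (2017).

\bibitem{Le} M.~Ledoux, \emph{The concentration of measure phenomenon}, Amer. Math. Soc., 2001.

\bibitem{Ri} I.~Rivin, \emph{Walks on groups, counting reducible matrices, polynomials, and surface and free group automorphisms}, Duke Math. J. \textbf{142} (2008).

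\bibitem{Ro} R.~Rossignol, \emph{Threshold for monotone symmetric properties through a logarithmic Sobolev inequality}, Ann. Probab. \textbf{34} (2006).

\bibitem{Sch} K.~Schmidt, \emph{Cocycles on ergodic transformation groups}, Macmillan, 1977.

\bibitem{Sh} P.~Shmerkin, \emph{On the exceptional set for absolute continuity of Bernoulli convolutions}, Geom. Funct. Anal. \textbf{24} (2014).

\bibitem{Th} W.~P. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. \textbf{19} (1988).

\bibitem{Tum} Y.~Tumarkin, \emph{Ergodic measures for periodic type $\Z^m$-skew-products over interval exchange transformations}, preprint, 2024.

\bibitem{Va} P.~P. Varj\'u, \emph{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. \textbf{32} (2019).

\bibitem{Ve} W.~A. Veech, \emph{Gauss measures for transformations on the space of interval exchange maps}, Ann. of Math. \textbf{115} (1982).

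\bibitem{Vi} M.~Viana, \emph{Ergodic theory of interval exchange maps}, Rev. Mat. Complut. \textbf{19} (2006).

\end{thebibliography}

\end{document}
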